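\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{ntheorem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\wt}{\widetilde}

\newtheorem{main}{Theorem}
\newtheorem{question}[main]{Question}
\newtheorem{prop}[main]{Proposition}
\newtheorem{lemma}[main]{Lemma}
\newtheorem{cor}[main]{Corollary}
\theorembodyfont{\upshape}
\newtheorem{defi}[main]{Definition}

\title{Hyperbolic groups, homology growth and sparse ramified coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every compact special cube complex has ramified coverings with hyperbolic fundamental group and arbitrarily sparse ramification. These coverings are manifolds if the complex is one, and they reproduce its $\ell^2$-Betti numbers over any given field up to an arbitrarily small normalized error. For every odd prime $p$ and every $n\ge 13$ we deduce the existence of a closed aspherical $n$-manifold with special hyperbolic fundamental group whose mod $p$ homology grows linearly in a degree smaller than $3n/7+1$. For these groups, the finiteness properties of kernels of virtual characters miss the bound given by the usual $\ell^2$-Betti numbers by an amount linear in $n$.
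\end{abstract}

\section{Introduction}

A group has type $\mathscr{F}_k$ if it acts freely on a contractible CW-complex with finitely many orbits of cells of dimension at most $k$. It then has type ${\rm FP}_k(\F)$ over every field $\F$. Llosa Isenrich and Py~\cite{lip} proved that the fundamental group of a closed arithmetic complex hyperbolic manifold of the simplest type, of real dimension $n$, virtually maps onto $\Z$ with kernel of type $\mathscr{F}_{n/2-1}$. This is the most that its $\ell^2$-Betti numbers permit. We show here that other aspherical manifolds with hyperbolic fundamental group behave very differently, even when they have an abundance of virtual characters. The reason is a general one: hyperbolicity can be imposed on any special cube complex at almost no cost in homology.

Special cube complexes are those of Haglund and Wise~\cite{hw}. Their fundamental groups are virtually RFRS~\cite{agol08}, so they have $\ell^2$-Betti numbers $b_j^{(2)}(X;\F)$ over every field $\F$, which are the usual ones for $\F=\Q$; see Section~\ref{sec:rank}. By a {\it ramified covering} we mean a composition of finite coverings and of double coverings ramified along intersections of two hyperplanes; see Section~\ref{sec:elem}.

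\begin{main}\label{th:approx}
Let $X$ be a compact connected virtually special cube complex, let $\F$ be a field and let $\varepsilon, R>0$. There is a ramified covering $f:Y\to X$, where $Y$ is a compact connected special cube complex, with the following properties.
\begin{enumerate}
\item The group $\pi_1(Y)$ is hyperbolic.
\item If $X$ is a closed PL manifold, so is $Y$.
\item Among the points of $Y$ above the vertices of $X$, those within distance $R$ of the ramification locus, for the metric lifted from $X$, form a proportion at most $\varepsilon$.
\item For every finite covering $Y'\to Y$ and every $j$,
$$\left|\frac{b_j(Y';\F)}{\deg (Y'\to X)}-b_j^{(2)}(X;\F)\right|\le \varepsilon .$$
\end{enumerate}
\end{main}

Homology growth is easy to compute for direct products, and Theorem~\ref{th:approx} transfers such computations to hyperbolic groups. Our main application is the following.

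\begin{main}\label{th:singer}
Let $p$ be an odd prime. Let $m\ge 1$ and $n\ge 7m$ be integers of the same parity. There exist a closed aspherical PL $n$-manifold $Y$ with special hyperbolic fundamental group, an integer $j\le \frac{n-m}{2}$ and a constant $c>0$ such that
$$b_j(Y';\F_p)\ge c\,\deg(Y'\to Y)$$
for every finite covering $Y'\to Y$.
\end{main}

This covers all odd $n\ge 7$ and all even $n\ge 14$. Taking $m$ maximal gives $j<3n/7+1$.

\begin{cor}\label{cor:fin}
Let $Y$ be as in Theorem~\ref{th:singer}. No finite index subgroup of $\pi_1(Y)$ maps onto $\Z$ with kernel of type ${\rm FP}_{(n-m)/2}(\F_p)$. In particular no such kernel has type $\mathscr{F}_{(n-m)/2}$.
\end{cor}

Let us place these results in context. By the work of Kielak~\cite{kielak} and Fisher~\cite{fisher}, an infinite virtually RFRS group of type ${\rm FP}_k(\F)$ virtually maps onto $\Z$ with kernel of type ${\rm FP}_k(\F)$ exactly when its $\ell^2$-Betti numbers over $\F$ vanish up to degree $k$. For closed aspherical manifolds, the Singer conjecture over $\F$ predicts this vanishing for all $k<n/2$. Choi~\cite{choi} has recently proved the conjecture over $\Q$ and $\F_2$ for manifolds with special fundamental group. Hence the groups of Corollary~\ref{cor:fin} do virtually map onto $\Z$ with kernel of type ${\rm FP}_k(\Q)$ for all $k<n/2$. Chen~\cite{chen} has proved the conjecture over all fields for real hyperbolic manifolds with virtually RFRS fundamental group. Together with~\cite{lip}, this suggests:

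\begin{question}\label{qu}
Let $Y$ be a closed aspherical $n$-manifold with special hyperbolic fundamental group. Does $\pi_1(Y)$ virtually map onto $\Z$ with kernel of type $\mathscr{F}_{\lfloor n/2\rfloor-1}$?
\end{question}

Avramidi, Okun and Schreve~\cite{aos21} disproved the Singer conjecture over $\F_p$, for $p$ odd, in odd dimensions $n\ge7$ and even dimensions $n\ge 14$. Their groups contain $\Z^2$, and their even-dimensional examples are products. They later found hyperbolic examples, of dimension $7$ when $p$ is large~\cite{aos24}. Li, Ma and Zheng~\cite{lmz} extended this to each odd $n\ge 7$, for all but finitely many $p$. The growth exhibited by these hyperbolic examples lies in the degrees $(n\pm1)/2$, so they do not bear on Question~\ref{qu}. To our knowledge, no hyperbolic counterexample was known in even dimension, or in a degree further from the middle. Corollary~\ref{cor:fin} answers Question~\ref{qu} negatively, with a gap of about $n/14$.

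Theorem~\ref{th:approx} also gives upper bounds. For even-dimensional real or complex hyperbolic manifolds, the Euler characteristic is a fixed nonzero multiple of the simplicial volume $\|\cdot\|$. No lower bound of this kind survives for hyperbolic groups.

\begin{cor}\label{cor:vol}
Let $n\ge 6$ be even, let $\F$ be a field and let $\varepsilon>0$. There is a closed oriented aspherical $n$-manifold with special hyperbolic fundamental group, all of whose finite coverings $Y'$ satisfy $\sum_j b_j(Y';\F)\le \varepsilon \|Y'\|$.
\end{cor}

The idea of destroying flats by ramification is due to Gromov~\cite{gromov87}, and Brady~\cite{brady} carried it out for products of three graphs. In higher dimensions one meets an obstacle pointed out by Bestvina (see~\cite{brady,kropholler}): a flat strip between two components of the ramification locus unfolds to a new flat. Moreover, we need the locus to be sparse, although it has to meet every flat. Our proof rests on two observations. First, a flat rectangle of size $a\times b$ has $ab$ chances to meet a random locus, while there are only $e^{O(a+b)}$ rectangles to consider. A random locus of any positive density therefore meets all large rectangles. Second, one can ramify in stages, each much sparser than the previous one. The strips created at one stage are then so wide that the earlier stages have already cut them.

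We should say what these methods do not achieve. Our manifolds carry locally ${\rm CAT}(0)$ metrics, and we do not claim that they carry Riemannian metrics of negative curvature. In particular we do not settle the central problem of the subject, the conjecture that odd-dimensional real hyperbolic manifolds virtually fiber over the circle~\cite{kielaksurvey}.

Section~\ref{sec:hyp} contains the construction of the coverings. In Section~\ref{sec:hom} we estimate their homology and prove the results stated above.

\section{Sparse ramified coverings and hyperbolicity}\label{sec:hyp}

\subsection{Elementary ramified coverings}\label{sec:elem}

Apart from universal covers, all cube complexes are compact and nonpositively curved. In this section they may be disconnected. Coverings have constant degree, $\wt X$ is the disjoint union of the universal covers of the components of $X$, and $X$ is called {\it hyperbolic} if all its components have hyperbolic fundamental group. We write $|X|$ for the number of cubes of $X$. A map is {\it cubical} if it sends each cube onto a cube by a coordinate projection. A {\it family} is a union of pairwise disjoint embedded hyperplanes. To {\it subdivide along} a family is to cut in two each cube that it meets.

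Let $X'\to X$ be a finite covering. Let $\mathcal A_1,\mathcal A_2$ be two families in $X'$ with no common hyperplane, and let $B$ be a union of components of $\mathcal A_1\cap \mathcal A_2$. Near $B$, the space $X'$ is locally the product of $B$ with a disc. Suppose that $Y\to X'$ is a double covering away from $B$, which near $B$ is locally the product of the identity with $z\mapsto z^2$. Then $Y$ is a union of cubes and of products of a cube with an octagon, the latter lying above the cubes which meet $B$. After subdividing along $\mathcal A_1$ and $\mathcal A_2$ it becomes a cube complex. The link of a vertex above $B$ is the join of an $8$-cycle with a link of $B$, and the other links are unchanged by the double covering. Hence $Y$ is nonpositively curved, and it is a closed PL manifold if $X$ is.

\begin{defi}
We call such a map $Y\to X$ an {\it elementary ramified covering}. It is {\it $\delta$-sparse} if at most $\delta \deg(X'\to X)$ cubes of $X'$ meet $B$. Ordinary finite coverings also count as elementary ramified coverings, and are $\delta$-sparse for every $\delta$.
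\end{defi}

\begin{defi}
A cube complex $X$ is {\it sparsely hyperbolizable} if one can always build a finite tower
$$X=X_0\longleftarrow X_1\longleftarrow\cdots\longleftarrow X_r$$
in which $X_r$ is hyperbolic and $X_{i+1}\to X_i$ is a $\delta_i$-sparse elementary ramified covering. Here the numbers $\delta_i>0$ are prescribed arbitrarily and successively: $\delta_i$ may depend on the tower up to $X_i$.
\end{defi}

The goal of this section is the following result.

\begin{main}\label{th:sparse}
Every virtually special cube complex is sparsely hyperbolizable.
\end{main}

The essential case is a complex with a single new circle direction.

\begin{prop}\label{prop:circle}
Let $N$ be a hyperbolic cube complex and let $C\subset N$ be a nonempty locally convex subcomplex. Then $W=(N\times\{\ast\})\cup (C\times S^1)\subset N\times S^1$ is sparsely hyperbolizable.
\end{prop}

\noindent {\it Proof of Theorem~\ref{th:sparse}, assuming Proposition~\ref{prop:circle}.} Let $g:Z\to X$ be cubical and let $Y\to X$ be a $\delta$-sparse elementary ramified covering. Preimages of families under cubical maps are families. Hence $Z\times_XY\to Z$ is an elementary ramified covering, which is $\delta|Z|$-sparse, and $Z\times_XY\to Y$ is cubical. If $g$ is a local isometry, so is the latter map: on links above $B$, one only replaces a join factor which is a $4$-cycle by an $8$-cycle, in both the source and the target. Since the $\delta_i$ can be prescribed successively, we can thus pull back towers along cubical maps while keeping them as sparse as we wish.

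A local isometry is injective on fundamental groups, and its image is quasiconvex if the target is hyperbolic. So a complex with a local isometry to a sparsely hyperbolizable complex is sparsely hyperbolizable. By~\cite{hw}, it now suffices to treat Salvetti complexes $S$ of right-angled Artin groups.

We argue by induction on the number of generators, starting from a point. Removing one generator gives $S=S_1\cup (S_2\times S^1)\subset S_1\times S^1$, where $S_1$ is a smaller Salvetti complex and $S_2\subset S_1$ is locally convex. Build a tower over $S_1$ ending with a hyperbolic complex $N$, and pull it back by the projection $S\to S_1$. The new tower ends with $N\cup(C\times S^1)$, where the preimage $C$ of $S_2$ is locally convex. We continue it using Proposition~\ref{prop:circle}.\hfill $\Box$

\subsection{A random choice of hyperplanes}\label{sec:random}

We now fix $N$ and $C$ as in Proposition~\ref{prop:circle}. We shall use two standard facts about a locally finite cocompact ${\rm CAT}(0)$ cube complex~\cite[\S3]{genevois}. If it is not hyperbolic, it contains arbitrarily large square grids whose $1$-skeleta are isometrically embedded, and hence, by cocompactness, such a grid $\R^2$. If it is hyperbolic, there is an integer $D$ with the following property: whenever each member of one set of hyperplanes crosses each member of a second set, one of the two sets has at most $D$ elements.

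Fix such a $D\ge 2$ for $\wt N$. A convex subcomplex $Q\subset \wt N$ is {\it small} if it is crossed by at most $D+\dim N$ hyperplanes. Small subcomplexes have bounded diameter. By Agol's theorem~\cite{agol13}, $N$ is virtually special, and so its quasiconvex subgroups are separable~\cite{hw}. After replacing $N$ by a finite covering, and $C$ and $W$ by their preimages, we may therefore assume the following for every small $Q$.
\begin{enumerate}
\item[(S1)] Distinct hyperplanes of $\wt N$ crossing $Q$ have distinct images in $N$.
\item[(S2)] The preimage in $\wt N$ of any component of $C$ meets $Q$ in a convex, possibly empty, subcomplex.
\end{enumerate}
In particular the hyperplanes $H_1,\ldots,H_K$ of $N$ are embedded. In any covering of $N$, a hyperplane above $H_i$ is said to have {\it color} $i$. Distinct hyperplanes of the same color are disjoint.

Paths in $\wt N$ will be edge paths in the complex obtained by subdividing along all hyperplanes. An edge of this subdivision is half of a segment dual to a hyperplane $H$ of $\wt N$. We call $H$ its {\it type}, and we give the edge the color of $H$. A geodesic has at most two edges of type $H$. If it has two, it passes from one side of $H$ to the other and stays in $H$ in between; we then say that it {\it traverses} $H$.

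A geodesic of length $\ell$ is {\it $i$-rich} if at least $\ell/K$ of its edges have color $i$. Except possibly for the first and the last, these edges come in pairs of the same type. So if $\ell\ge 6K$, an $i$-rich geodesic traverses at least $\ell/(3K)$ hyperplanes of color $i$.

\begin{lemma}\label{lem:growth}
Let $M$ be a finite covering of $N$. There is a constant $a$ such that for each $\ell\ge1$, $M$ has a covering $M_\ell$ of degree at most $e^{a\ell}$ with the following property: distinct hyperplanes of $\wt N$ meeting a common path of length $\ell$ have distinct images in $M_\ell$.
\end{lemma}

\noindent {\it Proof.} We may treat the components separately and pass to a fixed finite covering. By~\cite{hw} we may then assume that $\wt M$ is a convex subcomplex of the Davis complex of a right-angled Coxeter group $\Lambda$, equivariantly for an embedding $\pi_1(M)<\Lambda$. We view $\Lambda$ inside ${\rm GL}_t(\Z)$ through the Tits representation.

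Let $r\neq r'$ be the reflections in two hyperplanes as in the statement. Then $rr'$ is conjugate to a nontrivial element of word length $O(\ell)$. Hence $rr'\not\equiv 1 \bmod q$, for an integer $q=e^{O(\ell)}$ which does not depend on the two hyperplanes. An element $g\equiv 1\bmod q$ cannot send one hyperplane to the other, since this would give $r'=grg^{-1}\equiv r$. The congruence subgroup of level $q$ has index at most $q^{t^2}$ and defines $M_\ell$.\hfill $\Box$

\medskip

The edges of a graph have length $1$, and the distance between two edges is the distance between their midpoints. A path in a graph is {\it reduced} if it is locally injective once the intervals on which it is constant are collapsed. A {\it side function} for a family $\Sigma$ is a locally constant $\Z/2$-valued function on its complement which changes value across each hyperplane of $\Sigma$.

\begin{lemma}\label{lem:random}
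Let $M$ be a finite covering of $N$, let $G$ be a finite connected graph which is not a tree, let $i$ be a color and let $w\ge1$ be an integer. There exist integers $h\ge 2w$ and $\ell\ge1$, a finite covering $M'\to M$, a finite connected covering $G'\to G$ of girth greater than $w$, and for each edge $e$ of $G'$ a family $\Sigma_e\subset M'$ of color $i$ with a side function $s_e$, such that:
\begin{enumerate}
\item $\Sigma_e\cap\Sigma_{e'}=\emptyset$ whenever $e\neq e'$ are at distance at most $w$;
\item given an $i$-rich geodesic of length $\ell$ in $\wt N$ and a reduced path of $h$ edges in $G'$, the geodesic traverses a hyperplane above $\Sigma_e$ for some edge $e$ of the path.
\end{enumerate}
\end{lemma}

\noindent {\it Proof.} Let $\Delta\ge 2$ bound the number of edges within distance $w$ of an edge, in all coverings of $G$. By Lemma~\ref{lem:growth} there is a constant $b$, depending only on $M$, such that the subdivision of $M_\ell$ has at most $e^{b\ell}$ edge paths of length $\ell$. Choose an integer $k\geq 1$ with
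$$\theta:=e^{b}\left(1-1/\Delta\right)^{k/(3K)}<1 .$$
Put $h=k(2w+1)$ and fix a finite connected covering $G'$ of girth greater than $2h$. A reduced path of $h$ edges in $G'$ is a geodesic, so it contains $k$ edges at mutual distances greater than $2w$.

Let $\ell\ge 6K$. For each hyperplane $H$ of color $i$ in $M_\ell$, choose a uniformly random total order on the edges of $G'$, independently for different $H$. We put $H$ in $\Sigma_e$ if $e$ comes first, in this order, among the edges within distance $w$ of $e$. This is the usual way of sampling a separated set, and it guarantees the first item.

Fix a geodesic and a path as in the second item. The geodesic traverses at least $\ell/(3K)$ hyperplanes of color $i$, and their images $H$ in $M_\ell$ are distinct. As $H$ ranges over these images and $e$ over the $k$ edges chosen above, the events $H\subset \Sigma_e$ are independent. Each has probability at least $1/\Delta$. The probability that none occurs is thus at most $(1-1/\Delta)^{k\ell/(3K)}$. Failure only depends on the image of the geodesic in $M_\ell$. If $c$ is the number of reduced paths of $h$ edges in $G'$, the second item therefore fails with probability at most $c\,\theta^\ell$. Since $c$ does not depend on $\ell$, this is less than $1$ for $\ell$ large.

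We fix such an $\ell$ and a successful choice. Finally we let $M'$ be the covering of $M_\ell$ associated with $H_1(M_\ell;\Z/2)$, and we replace each $\Sigma_e$ by its preimage. Every loop in $M'$ then crosses $\Sigma_e$ an even number of times, so side functions exist.\hfill $\Box$

\subsection{The construction}\label{sec:constr}

We build a tower $W=W_0\leftarrow W_1\leftarrow\cdots\leftarrow W_K$ with one stage for each color. The complex $W_i$ comes with cubical maps
$$\pi_i:W_i\to N_i,\qquad \rho_i:W_i\to G_i .$$
Here $N_i$ is a finite covering of $N$, subdivided along the colors $1,\ldots,i$, and $G_i$ is a finite connected graph which is not a tree. Two properties will be maintained.
\begin{enumerate}
\item[(A)] Each edge of $W_i$ is collapsed by exactly one of $\pi_i$ and $\rho_i$. The preimage of an open edge $e$ of $G_i$ is a product $C_e\times e$, where $C_e\subset N_i$ is the preimage of a component of $C$, and $\pi_i,\rho_i$ are the two projections.
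\item[(B)] For each small $Q$ and each vertex $x$ of $G_i$, the components of the compact space $F(Q,x):=Q\times_{N_i}\rho_i^{-1}(x)$ are simply connected.
\end{enumerate}
We write $Q_e=Q\times_{N_i}C_e$. By (S2) this is a convex subcomplex of $Q$, possibly empty.

For $i=0$ we take $N_0=N$, and we let $G_0$ be a bouquet with one circle for each component of $C$. Both properties hold, with $F(Q,x)=Q$. We set $h_0=0$.

Suppose that $W_{i-1}$ has been built. Choose an integer
\begin{equation}\label{eq:w}
w_i\ge 2h_{i-1}+4
\end{equation}
and apply Lemma~\ref{lem:random} to $N_{i-1}$, $G_{i-1}$, the color $i$ and $w_i$. We obtain integers $h_i,\ell_i$, coverings $N_i\to N_{i-1}$ and $G_i'\to G_{i-1}$, and families $\Sigma_e$ with side functions $s_e$. Let $W'\to W_{i-1}$ be the pullback of the covering $N_i\times G'_i\to N_{i-1}\times G_{i-1}$. Let $m_e$ be the midpoint of an edge $e$ of $G'_i$. We orient $e$, so that it has a lower and an upper half.

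Cut $W'\times \Z/2$ along all the levels $C_e\times\{m_e\}\times \Z/2$. For $y\in C_e\setminus\Sigma_e$, glue the lower copy of $(y,m_e,t)$ to the upper copy of $(y,m_e,t+s_e(y))$. For $y\in C_e\cap \Sigma_e$, identify all four copies. The result is $W_i$. It is a double covering of $W'$ ramified along
$$B=\bigcup_e\, (C_e\cap\Sigma_e)\times\{m_e\}.$$
This is a union of components of the intersection of two families: the preimage of the midpoints and the preimage of $H_i$. So $W_i\to W_{i-1}$ is an elementary ramified covering.

Let $G_i$ be obtained from $G'_i\times\Z/2$ by identifying the two copies of each $m_e$ to a new vertex of valence four, still called $m_e$. The maps $\pi_i$ and $\rho_i$ are the obvious ones, and (A) is clear. At the old vertices the spaces $F(Q,x)$ have not changed. The space $F(Q,m_e)$ consists of two copies of $Q_e$, glued along the part of $Q_e$ above $\Sigma_e$. By (S1), this part is empty or is a single hyperplane of $Q_e$. This proves (B).

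We now check sparsity. Fix a hyperplane $H$ of color $i$ in $N_i$. The edges $e$ with $H\subset\Sigma_e$ are at mutual distances greater than $w_i$. The balls of radius $w_i/2$ around them are disjoint, and each contains the midpoints of at least $w_i/2$ edges, because $G_i'$ is connected and has more than $w_i$ edges. So these edges form a proportion at most $2/w_i$ of all edges of $G_i'$, and at most $2|G_{i-1}|/w_i$ of those above any given edge of $G_{i-1}$. The lifts to $W'$ of a cube of $W_{i-1}$ are indexed by pairs of lifts of its two projections. Hence $W_i\to W_{i-1}$ is $\delta$-sparse for
$$\delta=2\,|G_{i-1}|\,|W_{i-1}|/w_i .$$
Since $w_i$ is chosen after $W_{i-1}$ and is only constrained from below, we can meet any prescribed bound.

\subsection{Absence of flats}

\noindent {\it Proof of Proposition~\ref{prop:circle}.} It remains to prove that $W_K$ is hyperbolic. If it is not, $\wt W_K$ contains a square grid $\R^2$ whose rows and columns are combinatorial geodesics. Lift $\pi_K$ to a cubical map $\pi$ from $\wt W_K$ to the subdivision of $\wt N$. Call an edge {\it vertical} if $\pi$ collapses it. The other edges inherit a type and a color from their images, and opposite sides of a square have the same type.

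Every type occurring in a row crosses every type occurring in a column. After exchanging the two directions if necessary, at most $D$ types occur in the columns. Let $\beta$ be a column and let $Q$ be the smallest convex subcomplex of $\wt N$ containing $\pi(\beta)$. The hyperplanes crossing $Q$ are those which meet $\pi(\beta)$. They are the types of its edges, together with at most $\dim N$ hyperplanes containing it. So $Q$ is small. We write $\beta_i$ and $\beta_i'$ for the images of $\beta$ in $G_i$ and $G_i'$.

\medskip

\noindent {\it Step 1: the path $\beta_K$ is reduced and has infinite length.} A subpath of $\beta$ without vertical edges defines a path in a component of some $F(Q,x)$. By (B), the map from this compact component to $W_K$ lifts to $\wt W_K$. Since $\beta$ is a geodesic, the subpath is finite. Thus $\beta$ has infinitely many vertical edges.

Suppose that $\beta_K$ arrives at a vertex $x$ and then leaves it through the same end of an edge $e$. The subpath of $\beta$ between the two corresponding vertical edges defines a path in $F(Q,x)$ whose endpoints lie in the same copy of the connected set $Q_e$. By (B) it is homotopic, relative to its endpoints, to a path in this copy. The two vertical edges are then dual to the same hyperplane of $\wt W_K$. This is impossible along a geodesic.

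\medskip

No square has two vertical directions, so the rows have no vertical edges. It follows that {\it all columns have the same images $\beta_i$ and $\beta_i'$}. Now take a row $\alpha$ through an endpoint of a vertical edge of $\beta$. It lies in one side of the carrier of the dual hyperplane. By (A), this side is the universal cover of a component of some $C_e$, so $\pi$ embeds it as a convex subcomplex. Hence $\pi(\alpha)$ is a bi-infinite geodesic.

\medskip

\noindent {\it Step 2: for $1\le i\le K$, the path $\beta_i$ has a reduced subpath of length $2h_i+4$.} We first examine the map $G_i\to G_i'$, which halves lengths. The image of a reduced subpath of $\beta_i$ can only turn back at a midpoint $m_e$. It does so when $\beta_i$ passes from one lower edge at $m_e$ to the other, or from one upper edge to the other. If no point of $Q$ lies above $\Sigma_e$, then $F(Q,m_e)$ consists of two disjoint copies of $Q_e$. The two lower edges are attached to different copies, and so are the two upper edges. Therefore:
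\begin{equation}\label{eq:turn}
\mbox{\it a turn at $m_e$ forces $Q$ to be crossed by a hyperplane above $\Sigma_e$.}
\end{equation}
By (S1), at most one hyperplane of color $i$ crosses $Q$. If two consecutive turns occur at $m_e$ and $m_{e'}$, we thus have $\Sigma_e\cap\Sigma_{e'}\neq\emptyset$. The reduced path between them has length greater than $w_i$. This follows from the first item of Lemma~\ref{lem:random} if $e\neq e'$, and from the bound on the girth if $e=e'$.

We now argue by descending induction, the case $i=K$ being Step 1. Take a reduced subpath of $\beta_i$ of length $2h_i+4$. Its image in $G_i'$ has length at least $2w_i$. If the image turns at most once, one of its reduced pieces has length at least $w_i$. If it turns at least twice, the same holds by the previous paragraph. As $G_i'\to G_{i-1}$ is a covering, $\beta_{i-1}$ has a reduced subpath of length $w_i$. By~\eqref{eq:w} this completes the induction.

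\medskip

\noindent {\it Step 3: a contradiction.} For some color $i$, the geodesic $\pi(\alpha)$ has an $i$-rich subpath of length $\ell_i$. Otherwise, in a subpath of length $\ell_1\cdots\ell_K$, each of the $K$ colors would account for a proportion less than $1/K$ of the edges. Fix such an $i$. Hyperplanes of color $i$ do not cross each other, so the columns have no edges of color $i$.

Suppose that $\pi(\alpha)$ traverses a hyperplane $H$ of color $i$. Let $u$ and $u'$ be the vertices of $\alpha$ immediately before and after the part which is mapped into $H$. Their images lie on no hyperplane of color $i$, since any such hyperplane would cross $H$. Hence the images of the columns through $u$ and $u'$ avoid all hyperplanes of color $i$. Apply~\eqref{eq:turn} to one of these columns. It shows that the subpath of $\beta_i$ given by Step 2 has a reduced image in $G'_i$. This image has length $h_i+2$, so it contains a reduced path of $h_i$ whole edges.

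By the second item of Lemma~\ref{lem:random}, we can now choose $H$ above $\Sigma_e$, for one of these edges $e$. The function $s_e$ is constant along the column through $u$, and constant with the other value along the column through $u'$. Consider a time interval during which $\beta_i'$ runs once through $e$. During this interval $\beta_i$ uses the lower half of $e$ in some sheet $t\in\Z/2$ and the upper half in some sheet $t'$. By the gluing rule defining $W_i$, the value of $s_e$ along each of our two columns must be $t'-t$. This is a contradiction.\hfill $\Box$

\section{Homology growth}\label{sec:hom}

Theorem~\ref{th:approx} concerns all finite coverings of $Y$, and these are not coverings of $X$. To compare their homology with that of $X$, we work with a class of Betti numbers which is closed under limits.

\subsection{Rank functions}\label{sec:rank}

From now on complexes are connected. A {\it rank function} on a ring, or Sylvester matrix rank function, assigns a number $\rk(A)\geq 0$ to each matrix $A$ over the ring, in such a way that $\rk(0)=0$, $\rk(1)=1$, $\rk(AA')\le\min(\rk\, A,\rk\, A')$ and
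$$\rk\begin{pmatrix}A&\ast\\0&A'\end{pmatrix}\ge \rk\begin{pmatrix}A&0\\0&A'\end{pmatrix}=\rk\, A+\rk\, A' .$$
Such a function is subadditive, and deleting a row or a column changes it by at most $1$. Rank functions form a compact set for the topology of pointwise convergence.

Let $X$ be a finite CW-complex with $c_j$ cells of dimension $j$, and let $\partial_j$ be the boundary matrices of $\wt X$ over $\F[\pi_1(X)]$. For a rank function on this ring we set
$$b_j^{\rk}(X)=c_j-\rk\,\partial_j-\rk\,\partial_{j+1}.$$
This number is invariant under subdivision, since the two chain complexes become isomorphic after adding elementary acyclic summands. Let $I_j(X)\subset\R$ be the set of its values as $\rk$ varies. Permutation representations show that
\begin{equation}\label{eq:cover}
\frac{b_j(X';\F)}{\deg(X'\to X)}\in I_j(X)
\end{equation}
for every finite covering $X'\to X$.

If $\pi_1(X)$ is RFRS, its group algebra embeds in a Hughes-free division ring~\cite{jaikin}. The rank over this division ring defines $b_j^{(2)}(X;\F)$. These numbers are multiplicative under finite coverings, which extends their definition to virtually RFRS groups. They satisfy Poincar\'e duality and the K\"unneth formula, and those of a $\pi_1$-injective subcomplex can be computed with the division ring of the ambient group. See~\cite{aos24,fisher} for this theory.

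We need the following special case of~\cite[Lemma 3.3]{chen}, which builds on~\cite{kielak,os}. Let $\Gamma$ be an infinite finitely generated RFRS group, let $A$ be a matrix over $\F[\Gamma]$ and let $\eta>0$. Then $\Gamma$ has a finite index subgroup $\Gamma_0$ with the following property. If $\Gamma_1<\Gamma_0$ has finite index $d$ in $\Gamma$ and we view $A$ as a matrix over $\F[\Gamma_1]$ by restriction of scalars, then for every rank function on $\F[\Gamma_1]$ the number $\rk(A)/d$ is within $\eta$ of the Hughes-free rank of $A$. Applying this to the boundary matrices gives:

\begin{prop}\label{prop:chen}
Let $X$ be a finite complex with infinite virtually RFRS fundamental group and let $\eta>0$. There is a finite covering $X_0\to X$, of some degree $d$, such that for all $j$ every element of $\frac1d I_j(X_0)$ is within $\eta$ of $b_j^{(2)}(X;\F)$.
\end{prop}

Sparse ramification almost preserves this property.

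\begin{lemma}\label{lem:semi}
Let $X$ be a cube complex and let $\eta>0$. There exists $\delta>0$ such that for every $\delta$-sparse elementary ramified covering $Y\to X$, of degree $d$, and every $j$, the set $\frac1d I_j(Y)$ lies in the $\eta$-neighborhood of $I_j(X)$.
\end{lemma}

\noindent {\it Proof.} Let $\Phi$ be the fundamental group of the $1$-skeleton of $X$, and fix a maximal tree. The boundaries of the squares give a finite set $\mathcal R\subset \Phi$ of defining relators for $\pi_1(X)$. Choose a base vertex in each cube, and join it inside the cube, by edge paths, to the base vertices of its codimension one faces. This gives matrices $A_j$ over $\F[\Phi]$ which lift the $\partial_j$.

Let $Y\to X$ be $\delta$-sparse of degree $d$, and let $\rk$ be a rank function on $\F[\pi_1(Y)]$. There is no ramification over the $1$-skeleton. Lifting loops therefore defines a ring homomorphism
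$$\lambda:\F[\Phi]\to M_d(\F[\pi_1(Y)])$$
which sends the elements of $\Phi$ to monomial matrices. Then $\rk'=\frac1d\,\rk\circ\lambda$ is a rank function on $\F[\Phi]$.

Consider the pairs made of a cube of $X$ and a lift to $Y$ of its base vertex. Call such a pair {\it regular} if the corresponding cube of the intermediate covering $X'$ does not meet $B$. At most $\delta d$ pairs are not regular. The boundary of a regular square lifts to a contractible loop, so
\begin{equation}\label{eq:rel}
\rk'(r-1)\le\delta\qquad (r\in\mathcal R).
\end{equation}
Give $Y$ its decomposition into cubes and products of cubes with octagons. The regular pairs correspond to the cells of the first kind, and there are at most $\delta d$ cells of the second kind. In $\lambda(A_j)$ and in the $j$-th boundary matrix of $Y$, keep only the rows and columns indexed by regular pairs. The two submatrices agree, up to multiplying rows and columns by group elements. Consequently
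\begin{equation}\label{eq:close}
\left|\tfrac1d\, b_j^{\rk}(Y)-\left(c_j-\rk' A_j-\rk' A_{j+1}\right)\right|\le 10\,\delta .
\end{equation}

If the lemma were false, we would find counterexamples with $j$ fixed and $\delta\to 0$. Let $\rk_\infty$ be an accumulation point of the corresponding functions $\rk'$. By~\eqref{eq:rel} it vanishes on the ideal generated by the elements $r-1$. By subadditivity it descends to a rank function on $\F[\pi_1(X)]$. By~\eqref{eq:close}, the numbers $\frac1d b_j^{\rk}(Y)$ accumulate at $b_j^{\rk_\infty}(X)\in I_j(X)$. This is a contradiction.\hfill $\Box$

\subsection{Conclusion of the proofs}

\noindent {\it Proof of Theorem~\ref{th:approx}.} If $\pi_1(X)$ is trivial we take $Y=X$. Otherwise it is infinite, and we let $X_0$ be given by Proposition~\ref{prop:chen} with $\eta=\varepsilon/2$. We build a tower $(X_i)$ over $X_0$ using Theorem~\ref{th:sparse}. We can take all $X_i$ connected. Indeed, at each stage some component of the intermediate covering satisfies the same sparsity bound as the whole, and we keep only a component above it.

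Give $X_i$ the metric lifted from $X$, and let $V_i\subset X_i$ be the preimage of the vertices of $X$. There is a constant $\kappa_i\geq 1$ such that, in any covering of $X_i$, at most $\kappa_i$ points above $V_i$ lie within distance $R$ of a given cube. We prescribe $\delta_i$ so small that $\kappa_i\delta_i\le 2^{-i-1}\varepsilon$, and that Lemma~\ref{lem:semi} holds for $X_i$ with $\eta=2^{-i-2}\varepsilon$. The tower ends with a hyperbolic complex. By Agol's theorem~\cite{agol13}, we can extend it by one finite covering so that its last term $Y$ is special.

The first two items are clear. Points above the vertices of $X$ are never ramified, and all the maps in the tower are $1$-Lipschitz. So the proportion of these points within distance $R$ of the preimage of the $i$-th ramification locus is at most $\kappa_i\delta_i$. Summing over $i$ gives the third item. Finally, by induction on $i$, every element of $I_j(X_i)/\deg(X_i\to X)$ is within $(1-2^{-i-1})\varepsilon$ of $b_j^{(2)}(X;\F)$. Together with~\eqref{eq:cover}, applied to $Y$, this gives the fourth item.\hfill $\Box$

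\medskip

For a flag complex $K$, let $P_K$ be the quotient of the Davis complex of the associated right-angled Coxeter group by the commutator subgroup~\cite{davis}. It is a virtually special cube complex, and it is a closed orientable PL $n$-manifold when $K$ is a PL $(n-1)$-sphere. Let $\Sigma$ be the surface obtained when $K$ is a pentagon; it satisfies $b_1^{(2)}(\Sigma;\F)>0$ for all $\F$. The next result is due to Avramidi, Okun and Schreve~\cite{aos21}. We recall their argument, since we need it for cube complexes and for the numbers $b_j^{(2)}(\,\cdot\,;\F_p)$ as defined above.

\begin{prop}\label{prop:aos}
For each odd prime $p$ there is a closed PL $7$-manifold $M$ which is a virtually special cube complex and satisfies $b_a^{(2)}(M;\F_p)>0$ for some $a\le 3$.
\end{prop}

\noindent {\it Proof.} Write $b_j(K)$ for $b_j^{(2)}(P_K;\F_p)$. Call $n$ {\it bad} if some full subcomplex $K$ of a flag PL $(n-1)$-sphere $T$ has $b_j(K)>0$ for some $j>n/2$.

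Let $L$ be a flag triangulation of the Moore space $S^2\cup_p D^3$. Since $H_3(L;\F_2)=0$, its octahedralization $OL$ is a full subcomplex of a flag PL $6$-sphere~\cite{ados}. The complex $P_{OL}$ is a finite covering of the Salvetti complex of $L$, whose fourth $\ell^2$-Betti number over $\F_p$ equals $\dim H_3(L;\F_p)=1$~\cite{aos21,fhl}. Hence $7$ is bad.

Let $n\le 7$ be the least bad integer, with $K$, $T$ and $j$ as above. Let $v$ be a vertex of a full subcomplex $J\subset T$. Its link $J_v$ in $J$ is a full subcomplex of a flag PL $(n-2)$-sphere. The complex $P_J$ is obtained by joining two copies of $P_{J-v}$ by cylinders over copies of $P_{J_v}$. By minimality $b_j(J_v)=0$, so the Mayer--Vietoris sequence shows that $b_j(J-v)>0$ implies $b_j(J)>0$. Adding vertices to $K$ one at a time, we get $b_j(T)>0$.

If $n$ were even, we would have $j-1>(n-1)/2$ and hence also $b_{j-1}(J_v)=0$. Then $b_j(J)>0$ would imply $b_j(J-v)>0$, and removing all the vertices would give a contradiction. So $n$ is odd. By Poincar\'e duality $b_{n-j}(T)>0$, with $n-j\le (n-1)/2$. We take $M=P_T\times\Sigma^{(7-n)/2}$.\hfill $\Box$

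\medskip

\noindent {\it Proof of Theorem~\ref{th:singer}.} Write $n=7m+2s$ and let $X=M^m\times\Sigma^s$, with $M$ as in Proposition~\ref{prop:aos}. By the K\"unneth formula, $b_j^{(2)}(X;\F_p)>0$ for
$$j=am+s\le 3m+s=\frac{n-m}{2}.$$
Apply Theorem~\ref{th:approx} with $\F=\F_p$ and $\varepsilon=\frac12 b_j^{(2)}(X;\F_p)$. The resulting manifold $Y$ is nonpositively curved, hence aspherical, and the required inequality holds with $c=\varepsilon\deg(Y\to X)$.\hfill $\Box$

\medskip

\noindent {\it Proof of Corollary~\ref{cor:fin}.} Suppose that $\Gamma<\pi_1(Y)$ has finite index and that $\phi:\Gamma\to\Z$ is onto, with kernel $\Lambda$ of type ${\rm FP}_{(n-m)/2}(\F_p)$. For $j$ as in Theorem~\ref{th:singer} and every $r\ge1$, the Wang sequence gives
$$b_j(\phi^{-1}(r\Z);\F_p)\le b_j(\Lambda;\F_p)+b_{j-1}(\Lambda;\F_p)<\infty .$$
The left-hand side is at least $cr$, which is absurd for $r$ large.\hfill $\Box$

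\medskip

\noindent {\it Proof of Corollary~\ref{cor:vol}.} Let $K$ be the boundary of the icosahedron. Then $P_K$ is a closed hyperbolic $3$-manifold, tiled by right-angled dodecahedra. It virtually fibers over the circle~\cite{agol08}, so all its $\ell^2$-Betti numbers over $\F$ vanish~\cite{fisher}. The same holds for $X=P_K\times P_K\times\Sigma^{(n-6)/2}$. On the other hand $\|X\|>0$, and $\|Y'\|\ge \deg(Y'\to X)\,\|X\|$ for every ramified covering $Y'\to X$~\cite{gromov82}. It remains to apply Theorem~\ref{th:approx} with error $\varepsilon\|X\|/(n+1)$.\hfill $\Box$

\begin{thebibliography}{99}

\bibitem{agol08} I. Agol, {\it Criteria for virtual fibering}, J. Topol. 1 (2008).

\bibitem{agol13} I. Agol, {\it The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem{ados} G. Avramidi, M. W. Davis, B. Okun and K. Schreve, {\it The action dimension of right-angled Artin groups}, Bull. Lond. Math. Soc. 48 (2016).

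\bibitem{aos21} G. Avramidi, B. Okun and K. Schreve, {\it Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. 226 (2021).

\bibitem{aos24} G. Avramidi, B. Okun and K. Schreve, {\it Homology growth, hyperbolization, and fibering}, Geom. Funct. Anal. 34 (2024).

\bibitem{brady} N. Brady, {\it Branched coverings of cubical complexes and subgroups of hyperbolic groups}, J. London Math. Soc. 60 (1999).

\bibitem{chen} J. G. Chen, {\it The $\F_p$-Singer conjecture for hyperbolic manifolds}, arXiv:2612.35185.

\bibitem{choi} Choi, {\it Singer vanishing and Gal's conjecture}, arXiv:2612.19833.

\bibitem{davis} M. W. Davis, {\it The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{fisher} S. P. Fisher, {\it Improved algebraic fibrings}, Compos. Math. 160 (2024).

\bibitem{fhl} S. P. Fisher, S. Hughes and I. J. Leary, {\it Homological growth of Artin kernels in positive characteristic}, Math. Ann. 389 (2024).

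\bibitem{genevois} A. Genevois, {\it Hyperbolicities in ${\rm CAT}(0)$ cube complexes}, Enseign. Math. 65 (2019).

\bibitem{gromov82} M. Gromov, {\it Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem{gromov87} M. Gromov, {\it Hyperbolic groups}, in Essays in group theory, Springer, 1987.

\bibitem{hw} F. Haglund and D. T. Wise, {\it Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem{jaikin} A. Jaikin-Zapirain, {\it The universality of Hughes-free division rings}, Selecta Math. 27 (2021).

\bibitem{kielak} D. Kielak, {\it Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020).

\bibitem{kielaksurvey} D. Kielak, {\it Virtual fibring of manifolds and groups}, arXiv:2510.01805.

\bibitem{kropholler} R. Kropholler, {\it Hyperbolic groups with finitely presented subgroups not of type $F_3$}, with an appendix by G. Gardam, Geom. Dedicata 213 (2021).

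\bibitem{lmz} Y. Li, J. Ma and F. Zheng, {\it Virtual fibering obstructions and quasi-isometry classes in high dimensions}, arXiv:2612.49861.

\bibitem{lip} C. Llosa Isenrich and P. Py, {\it Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices}, Invent. Math. 235 (2024).

\bibitem{os} B. Okun and K. Schreve, {\it Orders and fibering}, arXiv:2403.16102.

\end{thebibliography}

\end{document}
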